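# Near-linear sample compression by binary search on ranks

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sample compression conjecture asserts that every concept class of VC dimension $d$ has a compression scheme of size $O(d)$. The best general bound is $O(d^2\log^2 d)$. We prove the bound $O(d\log L\,(\log\log L)^2)$, where $L$ is the Littlestone dimension. We also prove that every class on $\{0,1\}^b$ has a scheme of size $O(d\log b\,(\log\log b)^2)$, where the previous bound was $O(\min\{db,\ d^2\log^2 d\})$. Thus the conjecture holds up to a factor $\log^{1+o(1)}d$ whenever the instances, or the concepts, can be written with $\mathrm{poly}(d)$ bits.

## 1. Introduction

Let $\mathcal C\subseteq\{0,1\}^X$. A *sample compression scheme* for $\mathcal C$ is a decoder $\rho$ that maps a labelled set of examples and a bit string to a function $X\to\{0,1\}$. For every finite $S\subseteq X$ and every $c\in\mathcal C$, there must be a subset $U\subseteq S$ and a string $\sigma$ such that
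$$\rho(c|_U,\sigma)(x)=c(x)\qquad\text{for all }x\in S.$$
The *size* of the scheme is a uniform bound on the number of retained examples plus the number of bits.

In Catoni's PAC-Bayesian generalization bounds [3, §2.2], the size of a compression scheme plays exactly the same role as the VC dimension. Whether small VC dimension implies small compression size was asked by Littlestone and Warmuth [10]. Floyd and Warmuth [6] conjectured that size $O(d)$ is always possible, and this remains open [5].

### Previous results

Write $d$ for the VC dimension and $L$ for the Littlestone dimension, which is the optimal online mistake bound [9]. One always has $d\le L\le\log_2|\mathcal C|$. The known general bounds on the number of retained examples are as follows.

| Bound | Source |
|---|---|
| $L$, and hence $\log_2\lvert\mathcal C\rvert$ | Floyd and Warmuth [6]; see also [4] |
| $O(d\log\lvert S\rvert)$ | Freund [7] |
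| $O(d\,2^d\log\log\lvert\mathcal C\rvert)$ | Moran, Shpilka, Wigderson and Yehudayoff [12] |
| $O(d\,d^*)$, where $d^*<2^{d+1}$ is the dual VC dimension | Moran and Yehudayoff [13] |
| $O(d^2\log^2d)$ | Cai et al. [2], November 2026 |

### New results

All logarithms are to base 2, and all implied constants are absolute.

**Theorem 1.** Let $\mathcal C$ be a class of VC dimension $d\ge1$ and Littlestone dimension $L<\infty$, on an arbitrary domain. Put $\ell=\log(4L)$. Then $\mathcal C$ has a sample compression scheme using
$$O(d\,\ell\log^2\ell)\ \text{ examples}\qquad\text{and}\qquad O(d\log^2\ell)\ \text{ bits}.$$
If $\mathcal C$ is finite, the same holds with $\ell=\log\big(4\log|\mathcal C|\,/\,d\big)$.

**Corollary 2.** Let $\mathcal C$ have VC dimension $d\ge1$, and let $b\ge4$. If $X\subseteq\{0,1\}^b$, or if $|\mathcal C|\le2^b$, then $\mathcal C$ has a sample compression scheme of size
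$$O\big(d\log b\,(\log\log b)^2\big).$$

For arbitrary classes on $\{0,1\}^b$, the results in the table give $O(\min\{db,\ d^2\log^2d\})$. Corollary 2 improves the dependence on $b$ in the first term exponentially. For $b=d$, the size drops from $O(d^2)$ to $d\log^{1+o(1)}d$. It remains $d\cdot\mathrm{polylog}(d)$ when $b$ or $L$ is quasipolynomial in $d$.

Theorem 1 improves on the bound of [2] throughout the range $L=2^{o(d)}$. It also shows that a class requiring size $d^{1+\varepsilon}$ must have a domain that is doubly exponential in $d^{\varepsilon-o(1)}$.

We do not prove the full conjecture. The factor $\ell\log^2\ell$ remains, and for $L\ge2^d$, including $L=\infty$, we do not improve on [2].

### Method and credits

A set $T$ of sample points partitions the class into *cells*, according to the labels on $T$. We give the functions random integer ranks so that each cell has few top-ranked members. The decoder can list these members from $T$ alone.

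We maintain a random function $F$ that is correct with high probability at each sample point. The aim is to make $F$ top-ranked in its cell. Each round tries to halve the expected distance to the top rank, either by moving $F$ slightly or by adding points to $T$. If both attempts fail, a shadow-sample argument produces a large increase in the entropy of $F|_T$. The Sauer–Shelah lemma permits only $O(\ell)$ such increases.

Several ingredients come from earlier work:

- Cell representatives, the entropy potential, and decoding by multiplicative weights are used by Cai et al. [2].
- The use of minimax for compression is due to Moran and Yehudayoff [13].
- The paired shadow sample appears in [3], and its information-theoretic form in [15].
- The levels in Lemma 7 adapt the notion of irreducibility of Ghazi, Golowich, Kumar and Manurangsi [8].

The new ingredients are rankings of small height and the halving-or-entropy alternative of Lemma 3.

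## 2. Preliminaries

Until Section 6, $X$ is finite. Let $G\subseteq\{0,1\}^X$ be nonempty, with VC dimension at most $d$, where $d\ge1$. For $T\subseteq X$ and $f\in G$, the *$T$-cell* of $f$ is
$$[f]_T=\{g\in G: g|_T=f|_T\}.$$

We use von Neumann's minimax theorem and the following two facts.

**Sauer–Shelah lemma [14].** If $|T|\le m$ and $m\ge d$, there are at most $(em/d)^d$ distinct $T$-cells.

**Littlestone dimension [9].** The Littlestone dimension is monotone under inclusion. It equals $-1$ for the empty class and is nonnegative otherwise. If, for some $x$ and $i\ge0$, both subclasses $\{h:h(x)=0\}$ and $\{h:h(x)=1\}$ have dimension at least $i$, then the class has dimension at least $i+1$.

**Definition.** A *ranking of height $R$*, where $R\ge1$ is an integer, is a random function $r:G\to\{0,\dots,R\}$. For nonempty $V\subseteq G$, put
$$r(V)=\max_{f\in V}r(f),\qquad \mathrm{Top}_r(V)=\{f\in V:r(f)=r(V)\}.$$
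The ranking has *width $W$ up to size $M$* if $\mathbb E|\mathrm{Top}_r(V)|\le W$ for every $T$-cell $V$ with $|T|\le M$.

The decoder will use only the law of $r$, so the compression scheme is deterministic.

## 3. One round

Fix a ranking $r$ and a nonempty set $S\subseteq X$. A *state* is a pair $(T,F)$, where $T\subseteq S$ is deterministic and $F$ is a $G$-valued random variable, possibly dependent on $r$. New random functions are always specified by their conditional laws given $(r,F)$. In particular, the law of $r$ never changes.

Let $H$ denote Shannon entropy. Define
$$\Gamma(T,F)=\mathbb E\big[r([F]_T)-r(F)\big],\qquad \mathcal H(T,F)=H(F|_T),$$
$$D(F,F')=\max_{x\in S}\Pr[F(x)\ne F'(x)].$$

Enlarging $T$ cannot increase the gap $\Gamma$ and cannot decrease the entropy $\mathcal H$. If $F'|_T=F|_T$ almost surely, then
$$\mathcal H(T,F')=\mathcal H(T,F),\qquad \Gamma(T,F')=\Gamma(T,F)-\mathbb E[r(F')-r(F)].\tag{1}$$

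**Lemma 3.** Let $a,k\ge1$ be integers, and put $\delta=2^{-a}$. For every state $(T,F)$ there is a state $(T^+,F^+)$ such that
$$|T^+|\le|T|+(a+1)k,\qquad D(F,F^+)\le2\delta,$$
$$\Gamma(T^+,F^+)\le\Gamma(T,F),\qquad \mathcal H(T^+,F^+)\ge\mathcal H(T,F),$$
and at least one of the following holds:

- **(A)** $\Gamma(T^+,F^+)\le\frac12\Gamma(T,F)$;
- **(B)** $\mathcal H(T^+,F^+)\ge\mathcal H(T,F)+\delta k$.

*Proof.* Put $\Delta=\Gamma(T,F)$. For $T\subseteq U\subseteq S$, call a $G$-valued random variable $F'$ a *$U$-move* if
$$F'|_U=F|_U\ \text{ almost surely}\qquad\text{and}\qquad\mathbb E[r(F')-r(F)]\ge\Delta/2 .$$
The conditional laws of $U$-moves given $(r,F)$ form a compact convex polytope, possibly empty. Each probability $\Pr[F'(x)\ne F(x)]$ is linear on this polytope.

Let $s(U)$ be the minimum of $D(F,F')$ over all $U$-moves, with $s(U)=\infty$ if there are none. Every finite value of $s$ is at most 1.

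**Case 1: $s(T)\le\delta$.** Take $T^+=T$ and let $F^+$ be an optimal $T$-move. By (1), all the requirements hold, with alternative (A).

Now suppose $s(T)>\delta$. Start with $U=T$. While $s(U)<\infty$ and some $A\subseteq S$ with $|A|\le k$ satisfies
$$s(U\cup A)>2s(U),$$
replace $U$ by $U\cup A$.

After $j$ replacements, $s(U)>2^j\delta$. Since $2^a\delta=1$, the process stops after at most $a$ replacements. If the final value of $s(U)$ is finite, it stops after at most $a-1$ replacements.

**Case 2: the final value is $s(U)=\infty$.** A top-ranked member of $[F]_U$ agrees with $F$ on $U$, but it is not a $U$-move. Hence $\Gamma(U,F)<\Delta/2$. The state $(U,F)$ satisfies all the requirements, with alternative (A).

**Case 3: the final value is $s=s(U)\in(\delta,1]$.** Because the process stopped, every tuple $A\in S^k$ has a $(U\cup A)$-move $F_A$ with
$$D(F,F_A)\le2s.\tag{2}$$
By the minimax theorem, there is a distribution $Q$ on $S$ such that every $U$-move $F'$ satisfies
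$$\sum_{x\in S}Q(x)\Pr[F'(x)\ne F(x)]\ge s.\tag{3}$$
Each $F_A$ is a $U$-move, so (3) applies to it.

*Choosing a shadow sample.* For an array $z=(z_{i,0},z_{i,1})_{i=1}^k$ of points of $S$ and a vector $u\in\{0,1\}^k$, write $z_u=(z_{i,u_i})_{i=1}^k$.

Draw the entries of $z$ independently from $Q$. For fixed $u$ and $i$, the unselected point $z_{i,1-u_i}$ has law $Q$ and is independent of $z_u$. Averaging (3) therefore shows that some fixed array $z$ satisfies
$$2^{-k}\sum_{u\in\{0,1\}^k}\ \sum_{i=1}^k\Pr\big[F_{z_u}(z_{i,1-u_i})\ne F(z_{i,1-u_i})\big]\ge sk.\tag{4}$$
Let $T^+$ consist of $U$ and the entries of this array. Then
$$|T^+|\le|T|+(a-1)k+2k=|T|+(a+1)k.$$

*Defining $F^+$.* Draw $u$ uniformly from $\{0,1\}^k$, and toss a coin with heads probability $\delta/s$. Make these choices independently of each other and of $(r,F)$. On heads, draw $F^+$ from the conditional law of $F_{z_u}$. On tails, put $F^+=F$.

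By (2),
$$D(F,F^+)\le(\delta/s)\cdot2s=2\delta.$$
Moreover $F^+|_U=F|_U$ and $\mathbb E\,r(F^+)\ge\mathbb E\,r(F)$. By (1),
$$\Gamma(T^+,F^+)\le\Gamma(U,F^+)\le\Gamma(U,F)\le\Delta.$$

*The entropy gain.* Put $Y=F^+|_{T^+}$. Let $J$ be the set of indices $i$ for which $F^+$ and $F$ differ at $z_{i,0}$ or at $z_{i,1}$. The set $J$ is determined by $(F,Y)$, and (4) gives $\mathbb E|J|\ge\delta k$.

The functions $F^+$ and $F$ always agree at the selected point $z_{i,u_i}$. Thus, for $i\in J$, they differ at exactly one entry of the $i$th pair, and this determines $u_i$. Given $(F,Y)$, at most $2^{k-|J|}$ values of $u$ remain possible. Hence
$$H(u\mid F,Y)\le k-\delta k.$$
Since $u$ is uniform and independent of $F$,
$$H(Y\mid F)\ge I(u;Y\mid F)=k-H(u\mid F,Y)\ge\delta k.$$
Finally, $F|_U$ is a function of $Y$ and also a function of $F$. Therefore
$$H(Y)=H(F|_U)+H(Y\mid F|_U)\ge\mathcal H(T,F)+H(Y\mid F)\ge\mathcal H(T,F)+\delta k.$$
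This is alternative (B). ∎

## 4. From a ranking to a compression scheme

For a ranking of height $R$, fix the parameters
$$t=\lceil\log(8R)\rceil,\quad a=\lceil\log(32t)\rceil,\quad\delta=2^{-a},\quad k=256ad,\quad m=2t(a+1)k.\tag{5}$$
Then $t\ge3$, $a\ge7$, $\frac1{64t}<\delta\le\frac1{32t}$, and $m=O(dt\log^2t)$.

Since $32t\le2^a$ and $a(a+1)\le2^a$, we have $em/d\le2^{2a+6}<2^{4a}$. By the Sauer–Shelah lemma,
$$\text{every set of at most $m$ points has fewer than $2^{4ad}$ cells.}\tag{6}$$

Define weights on $G$ by
$$w_T(f)=\Pr\big[f\in\mathrm{Top}_r([f]_T)\big].$$
These depend only on the unlabelled set $T$ and the law of $r$.

**Proposition 4.** For every $S\subseteq X$ and $c\in G$, there are $T\subseteq S$ with $|T|\le m$ and a probability distribution $\mu$ on $G$ such that
$$\mu(f)\le w_T(f)\quad\text{for all }f\in G,\qquad\mu\{f:f(x)\ne c(x)\}\le\tfrac14\quad\text{for all }x\in S.$$

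*Proof.* If $S$ is empty, let $\mu$ be the law of a top-ranked member of $G$.

Otherwise start from the state $(\varnothing,c)$ and apply Lemma 3 exactly $2t$ times. The final state $(T,F)$ satisfies $|T|\le m$ and
$$\Pr[F(x)\ne c(x)]\le2t\cdot2\delta\le\tfrac18\qquad(x\in S).$$

If (B) held in $t$ or more rounds, the final entropy would be at least $t\delta k>4ad$. This contradicts (6). Hence (A) holds in at least $t$ rounds. The initial gap is at most $R$, so
$$\Gamma(T,F)\le R\,2^{-t}\le\tfrac18.$$
Ranks are integers, so $F\in\mathrm{Top}_r([F]_T)$ with probability at least $7/8$.

Let $F^*=F$ on this event, and otherwise let $F^*$ be any member of $\mathrm{Top}_r([F]_T)$. Let $\mu$ be the law of $F^*$. Its error probability at each point of $S$ is at most $1/4$. The event $F^*=f$ implies $f\in\mathrm{Top}_r([f]_T)$, so $\mu(f)\le w_T(f)$. ∎

In the language of [3], the normalization of $w_T$ is a localized, data-dependent prior. The posterior $\mu$ is accurate at every sample point, and its relative entropy from this prior is at most $\log\sum_fw_T(f)$. The weighted majority algorithm [11] turns this into exact reconstruction.

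**Proposition 5.** Suppose $G$ has a ranking of height $R$ and width $W$ up to size $m$, with parameters as in (5). Then $G$ has a compression scheme using
$$O(dt\log^2t+\log W)\ \text{ examples}\qquad\text{and}\qquad O\big((d\log t+\log W)\log t\big)\ \text{ bits}.$$

*Proof.* Given $S$ and $c$, take $T$ and $\mu$ from Proposition 4. By (6) and the width bound,
$$\sum_fw_T(f)=\sum_{T\text{-cells }V}\mathbb E|\mathrm{Top}_r(V)|\le N:=W2^{4ad}.$$

For a sequence $x_1,\dots,x_j$ of points of $S$, let $e_j(f)$ count the indices $i\le j$ with $f(x_i)\ne c(x_i)$. Give $f$ the weight $w_T(f)2^{-e_j(f)}$. Let $Z_j$ be the total weight, and let $v_j$ be the weighted majority vote, with ties resolved as 0.

Start with the empty sequence. Whenever $v_j$ is wrong at some point of $S$, append such a point. At least half of the weight is wrong there, so $Z_{j+1}\le\frac34Z_j$. On the other hand, $\mu\le w_T$ and Jensen's inequality give
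$$Z_j\ge\sum_f\mu(f)2^{-e_j(f)}\ge2^{-j/4}.$$
Thus $2^{-j/4}\le(3/4)^jN$. Since $\log(4/3)-1/4>1/7$, the process stops at some
$$j\le n:=\lceil7\log N\rceil=O(d\log t+\log W).$$
At that moment $v_j$ agrees with $c$ on all of $S$.

Retain the labelled set $U=T\cup\{x_1,\dots,x_j\}$, which has at most $m+n$ points. Using a fixed order on $X$, the side information records the multiplicity of each point of $U$ in the sequence. For each point of positive multiplicity, it also records whether that point belongs to $T$. These data determine $T$, the weights, and the vote $v_j$.

Given $U$, the side information has at most $2^n\binom{m+2n}{n}$ possible values. Since $n\ge d$, it takes $O(n\log(2+m/d))=O(n\log t)$ bits. ∎

## 5. Rankings of small height

Independent geometric ranks suffice for finite classes.

**Lemma 6.** Let $q\ge2$ and let $B\ge1$ be an integer. Let the variables $\xi(f)\in\{0,\dots,B\}$, for $f\in G$, be independent, with $\Pr[\xi(f)\ge i]=q^{-i}$ for $0\le i\le B$. If $V\subseteq G$ and $1\le|V|\le q^B$, then
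$$\mathbb E|\mathrm{Top}_\xi(V)|\le q+1.$$

*Proof.* Put $n=|V|$. Rank $B$ contributes $nq^{-B}\le1$ to the expectation. A rank $i<B$ contributes
$$n(q^{-i}-q^{-i-1})(1-q^{-i-1})^{n-1}\le q\int_{q^{-i-2}}^{q^{-i-1}}n(1-y)^{n-1}\,dy.$$
These intervals have disjoint interiors, and $\int_0^1n(1-y)^{n-1}dy=1$. ∎

A class of bounded Littlestone dimension can be arbitrarily large. We first enlarge it and assign deterministic levels, so that the number of top-level members of each cell is bounded.

**Lemma 7.** Let $\mathcal C\subseteq\{0,1\}^X$ be nonempty, with VC dimension at most $d$ and Littlestone dimension at most $L$, where $L\ge1$. Let $M\ge d$ be an integer. There are a class $G\supseteq\mathcal C$ of VC dimension at most $d$ and a map $\mathrm{lev}:G\to\{0,\dots,L\}$ such that every $T$-cell of $G$ with $|T|\le M$ has at most
$$\big((M+1)2^L\big)^L$$
members of maximal level.

*Proof.* For a partial function $p$ from $X$ to $\{0,1\}$, let $\lambda(p)$ be the Littlestone dimension of the set of concepts in $\mathcal C$ that extend $p$. Put
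$$M_i=(M+1)2^{L-i}\qquad(0\le i\le L).$$
Call $f\in\{0,1\}^X$ *$i$-good* if $\lambda(f|_J)\ge i$ for every $J\subseteq X$ with $|J|\le M_i$. Let $G$ consist of the functions that are $i$-good for some $i\in\{0,\dots,L\}$, and let $\mathrm{lev}(f)$ be the largest such $i$.

Every member of $\mathcal C$ is 0-good, so $\mathcal C\subseteq G$. On any set of at most $M+1$ points, every member of $G$ agrees with some member of $\mathcal C$. Since $M+1\ge d+1$, the class $G$ has VC dimension at most $d$.

Fix a $T$-cell $V$ with $|T|\le M$. Let $\tau$ be its common restriction to $T$, let $i$ be its maximal level, and let $V^*$ be the set of its members of level $i$. We prove the following by induction on $j=i,\dots,L$.

> **Claim.** If $p$ extends $\tau$, $\lambda(p)\le j$, and $|\mathrm{dom}\,p|\le M_j-1$, then at most $\prod_{h=i+1}^j(M_h+1)$ members of $V^*$ extend $p$.

*Base case $j=i$.* Suppose distinct $f,f'\in V^*$ extend $p$, and choose a point $x$ where they differ. The set $J=\mathrm{dom}\,p\cup\{x\}$ has at most $M_i$ points. Hence $\lambda(f|_J)\ge i$ and $\lambda(f'|_J)\ge i$. This gives $\lambda(p)\ge i+1$, a contradiction.

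*Inductive step $j>i$.* If $\lambda(p)<j$, the claim for $j-1$ applies directly. So assume $\lambda(p)=j$.

At each $x\notin\mathrm{dom}\,p$, at most one label preserves dimension $j$. Hence $p$ has a total extension $g$ such that
$$\lambda\big(p\cup\{(x,1-g(x))\}\big)<j\qquad\text{for all }x\notin\mathrm{dom}\,p.$$
The function $g$ is not $j$-good, since otherwise it would be a member of $V$ with level greater than $i$. So there is a set $J$ with $|J|\le M_j$ and $\lambda(g|_J)<j$.

Every total extension of $p$ extends one of the partial functions
$$p\cup g|_J,\qquad p\cup\{(x,1-g(x))\}\quad(x\in J\setminus\mathrm{dom}\,p).$$
There are at most $M_j+1$ of these. Each has $\lambda\le j-1$, and each has domain of size at most $2M_j-1=M_{j-1}-1$. Applying the inductive hypothesis to each proves the claim.

Now take $j=L$ and $p=\tau$. Since $M_h+1\le(M+1)2^L$ for $h\ge1$, the lemma follows. ∎

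## 6. Proofs of the main results

**Proof of Theorem 1.** We first assume that $X$ is finite. The arguments use $d$, $L$ and $|\mathcal C|$ only as upper bounds.

*The bound in terms of $|\mathcal C|$.* Take $G=\mathcal C$, and apply Lemma 6 with $q=2^d$ and $B=\lceil\log|\mathcal C|/d\rceil$. This gives a ranking of height $B$ and width $2^d+1$ up to every size. In (5) we have $t=O(\ell)$, so Proposition 5 gives the stated bounds.

*The bound in terms of $L$.* Let $K$ be a large absolute integer. Put $M=2^{KL}-1$ and $B=(K+1)L^2$, and take $G$ and $\mathrm{lev}$ from Lemma 7. If $V$ is a $T$-cell with $|T|\le M$, its set $V^*$ of top-level members has size at most $2^B$.

Take $\xi$ from Lemma 6 with $q=2$, and define
$$r(f)=(B+1)\,\mathrm{lev}(f)+\xi(f).$$
Then $\mathrm{Top}_r(V)=\mathrm{Top}_\xi(V^*)$. Thus $r$ has width 3 up to size $M$, and its height is at most $(2K+3)L^3$.

The parameters in (5) satisfy $t=O(\log(2KL))$ and, because $d\le L$,
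$$m=O\big(L\log^3(2KL)\big),$$
with constants independent of $K$. We may therefore fix $K$ so that $m\le2^{KL}-1=M$ for all $L\ge1$. Proposition 5 applies with $t=O(\ell)$. It gives the stated scheme for $G$, and hence for $\mathcal C\subseteq G$.

*Arbitrary domains.* We use the compactness argument of Ben-David and Litman [1]. Let $\mathcal M$ be the set of messages obeying the bounds just proved. Decoders are the points of the compact product space $\{0,1\}^{\mathcal M\times X}$.

For a given finite realizable sample, the success of a decoder depends on only finitely many coordinates. It is therefore a closed condition.

Any finite family of samples lies in a finite set $X'\subseteq X$. Restricting $\mathcal C$ to $X'$ increases neither its VC dimension, its Littlestone dimension, nor its cardinality. The finite case thus supplies a decoder that succeeds on this family, and we extend it arbitrarily to $\mathcal M\times X$. By compactness, one decoder succeeds on all finite realizable samples. ∎

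**Proof of Corollary 2.** If $X\subseteq\{0,1\}^b$, the Sauer–Shelah lemma gives $|\mathcal C|\le(e2^b)^d$, so $\log|\mathcal C|/d\le b+2$. If $|\mathcal C|\le2^b$, the same inequality is immediate. The second part of Theorem 1 applies with $\ell=O(\log b)$. ∎

## References

1. S. Ben-David and A. Litman. Combinatorial variability of Vapnik–Chervonenkis classes with applications to sample compression schemes. *Discrete Applied Mathematics* 86, 1998.
2. Y. Cai, V. Gupta, Y. Jiang, C. Liaw, A. Mehta, S. Moran, G. Velegkas, D. Wang and M. K. Warmuth. Near-quadratic sample compression for all VC classes. arXiv:2611.25011, 2026.
3. O. Catoni. PAC-Bayesian inductive and transductive learning. arXiv preprint, May 2006.
4. H. Chase and J. Freitag. Bounds in query learning. arXiv:1904.10122, 2019.
5. A. Chernikov. Proper sample compression schemes for VC classes. arXiv:2611.40502, 2026.
6. S. Floyd and M. K. Warmuth. Sample compression, learnability, and the Vapnik–Chervonenkis dimension. *Machine Learning* 21, 1995.
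7. Y. Freund. Boosting a weak learning algorithm by majority. *Information and Computation* 121, 1995.
8. B. Ghazi, N. Golowich, R. Kumar and P. Manurangsi. Sample-efficient proper PAC learning with approximate differential privacy. *STOC*, 2021.
9. N. Littlestone. Learning quickly when irrelevant attributes abound: a new linear-threshold algorithm. *Machine Learning* 2, 1988.
10. N. Littlestone and M. K. Warmuth. Relating data compression and learnability. Manuscript, 1986.
11. N. Littlestone and M. K. Warmuth. The weighted majority algorithm. *Information and Computation* 108, 1994.
12. S. Moran, A. Shpilka, A. Wigderson and A. Yehudayoff. Teaching and compressing for low VC-dimension. arXiv:1502.06187, 2015.
13. S. Moran and A. Yehudayoff. Sample compression schemes for VC classes. *Journal of the ACM* 63, 2016.
14. N. Sauer. On the density of families of sets. *Journal of Combinatorial Theory, Series A* 13, 1972.
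15. T. Steinke and L. Zakynthinou. Reasoning about generalization via conditional mutual information. *COLT*, 2020.
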